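\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{nThm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\title{Rigidity and deformations of negatively curved Einstein cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We prove that a complete Einstein cone-manifold of dimension $n\geq3$, with bounded negative sectional curvature and cone angles at most $2\pi$, is infinitesimally rigid relative to its angles. The singular locus may have strata of every codimension. For a compact hyperbolic cone-manifold whose singular locus is a co-oriented submanifold of codimension $2$, with angles less than $2\pi$, we also show that every small change of the angles is realized by an Einstein cone metric.

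\medskip
\noindent{\bf Résumé.} Une cône-variété Einstein complète de dimension $n\geq3$, à courbure sectionnelle négative bornée et d'angles au plus $2\pi$, est infinitésimalement rigide à angles fixés, quel que soit son lieu singulier. Dans le cas hyperbolique compact, si ce lieu est lisse, co-orienté et de codimension $2$, toute petite variation d'angles inférieurs à $2\pi$ est réalisée par une métrique Einstein conique.

\section{Introduction}

Hodgson and Kerckhoff \cite{HK} proved two facts about hyperbolic cone $3$-manifolds that are singular along a link and have angles at most $2\pi$: they are rigid when the angles are fixed, and the angles can be varied freely. Mazzeo and Montcouquiol \cite{MM,M3}, and independently Weiss \cite{We}, later allowed the singular locus to have vertices. The bound on the angles cannot be dropped, as examples of Casson and Izmestiev show \cite{Iz}.

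In higher dimensions it is natural to deform among Einstein metrics. Adapting the method of Koiso \cite{Ko}, Montcouquiol \cite{M1} proved infinitesimal rigidity for compact hyperbolic cone-manifolds of any dimension, with angles less than $2\pi$, provided that the singular locus is a submanifold of codimension $2$. In \cite{M2} he constructed infinitesimal Einstein deformations that change the angles, when these are less than $\pi$, and he asked whether such deformations can be integrated. The related nonlinear constructions that we know of, outside K\"ahler geometry, need either a very wide tube about the singular locus \cite{FP,HJ} or a torus symmetry \cite{LS,Oz}.

The aim of this paper is to remove from the rigidity theorem the assumptions on the singular locus, on the constancy of the curvature and on compactness. We then use it to answer Montcouquiol's question, for all angles less than $2\pi$.

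\subsection{Presentation of the results}

Our main result is the following.

\begin{nThm}[\ref{rigid}]
Let $M$ be a complete Einstein cone-manifold of dimension $n\geq3$, with bounded negative sectional curvature, cone angles at most $2\pi$ and arbitrary singular locus. Then every infinitesimal Einstein deformation preserving the angles is trivial.
\end{nThm}

As in \cite{M1}, a deformation $h$ is said to preserve the angles if $h$ and $\n h$ are in $L^2$. We check in Section \ref{cones} that this includes the geometric deformations, however complicated the singular locus is. The theorem contains the main theorem of \cite{M1} and the hyperbolic case of \cite{MM}. To our knowledge it is new for hyperbolic cone-manifolds with stratified singular locus in every dimension $n\geq4$. It also applies to complex hyperbolic cone-manifolds.

As a consequence, a compact convex polytope of $\mathbb H^n$, $n\geq 3$, is locally determined by its dihedral angles (Corollary \ref{stoker}). This local form of Stoker's conjecture is proved for $n=3$ in \cite{M3}. For Euclidean polytopes of any dimension, see \cite{WX,Wi}.

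The second result is nonlinear.

\begin{nThm}[\ref{exist}]
Let $M$ be a compact hyperbolic cone-manifold of dimension $n\geq3$, whose singular locus is a co-oriented submanifold of codimension $2$ and whose angles are less than $2\pi$. Then $M$ belongs to a real-analytic family of Einstein cone metrics, parametrized by all nearby values of the angles.
\end{nThm}

The tangent space of this family accounts for all infinitesimal deformations. We do not prove that every Einstein cone metric close to $M$ is isometric to a member of the family.

Sections \ref{cones} and \ref{einstein} give the definitions and the Weitzenb\"ock formulas. Section \ref{dirac} contains the analytic statement on which the rest depends.

\begin{nThm}[\ref{gaffney}]
On a cone-manifold with bounded curvature and angles at most $2\pi$, if a form $\omega$ and $(d+\delta)\omega$ are in $L^2$, then so is $\n\omega$.
\end{nThm}

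This replaces the asymptotic expansions of \cite{M1,MM}. The proof is an induction on the dimension, based on Friedrich's eigenvalue estimate \cite{Fr}. Inductions over links of this kind go back to Cheeger's vanishing theorem \cite{Ch}; related self-adjointness results are in \cite{Chou,HLV,WXY}. Rigidity follows in Section \ref{rigidity}, by the Bochner argument of \cite{M1}.

Sections \ref{linear} and \ref{nonlinear} prove the second theorem. The difficulty is that along an edge of angle $\alpha$, a deformation in the Bianchi gauge behaves like $r^{2\pi/\alpha-2}$. For $\alpha>\pi$ this is unbounded and cannot be added to a metric. We solve the linear equation in that gauge, remove the singular terms by an explicit trivial deformation, and only then insert the result in the nonlinear equation.

\section{Cone-manifolds and their deformations}\label{cones}

Cone-manifolds of constant curvature are defined by induction \cite{Th}. A spherical cone-manifold of dimension $1$ is a circle, and its cone angle is its length. In dimension $m\geq2$, a cone-manifold of curvature $\kappa\in\{-1,0,1\}$ is a complete connected length space in which each point has a neighbourhood isometric to a ball about the tip of a cone
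$$d\rho^2+\mathrm{sn}_\kappa(\rho)^2g_N,\qquad \mathrm{sn}_\kappa(\rho)=\sinh\rho,\ \rho,\ \sin\rho .$$
The link $N$ is a compact connected spherical cone-manifold of dimension $m-1$. The cone angles are those of the links, and a point is regular if its link is the unit sphere.

We write $(C(N),g_0)$ for the flat cone over $N$. If $m\geq3$, then near any point other than its tip, $C(N)$ is isometric to an open subset of $\R\times C(N')$, where $N'$ is a link of $N$.

\begin{Def}\label{defcone}
A \emph{cone-manifold} is a complete connected length space $M$, with a closed subset $\Sigma$ and a smooth metric $g$ on $M\setminus\Sigma$ inducing the distance, such that each point has a neighbourhood identified with a ball about the tip of some $C(N)$. The identification must be a diffeomorphism between the regular parts, and satisfy
$$|g-g_0|=O(\rho),\qquad |\n^{g_0}g|=O(1).$$
The cone angles of $M$ are those of the cones $C(N)$.
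\end{Def}

This includes the cone-manifolds of \cite{M1}. In exponential coordinates, it also includes those modelled on real or complex hyperbolic space in the sense of \cite{Th}.

Tensors, curvature and distributional derivatives are always taken on $M\setminus\Sigma$, and $C_0^\infty$ means compact support in $M\setminus\Sigma$. We write $\<\cdot,\cdot\>$ and $\|\cdot\|$ for the $L^2$ product and norm, and $H^j$ for the tensors whose covariant derivatives of order at most $j$ are in $L^2$. Vector fields are identified with $1$-forms, and $\delta^*X=\frac12\Lie_Xg$.

\begin{Lem}\label{dense}
$C_0^\infty$ is dense in $H^1$.
\end{Lem}

\begin{proof}
Let $u\in H^1$. Cutting off at infinity and replacing $u$ by $u\min(1,R/|u|)$ with $R\to\infty$, we may assume that $u$ is bounded and has bounded support. Let $d$ be the distance to $\Sigma$. On bounded sets, $\{d<t\}$ has volume $O(t^2)$; on $C(N)$ this follows by induction from the product structure and scaling. So the functions $\chi_j=\min(1,\max(0,2+j^{-1}\log d))$ satisfy $\|u\,d\chi_j\|^2=O(1/j)$. Hence $\chi_ju\to u$ in $H^1$, and it remains to mollify.
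\end{proof}

We now check that polyhedral deformations which fix the angles are $H^1$, up to a trivial deformation. Let $M$ be a compact cone-manifold of curvature $\pm1$, triangulated by geodesic simplices so that $\Sigma$ lies in the codimension $2$ skeleton. Vary the edge lengths smoothly, and identify the simplices by smooth families of diffeomorphisms that agree on common faces. This gives piecewise smooth metrics $g_t$, with derivative $\dot g$ at $t=0$.

\begin{Prop}\label{poly}
Suppose that the total angle about each simplex of codimension $2$ has zero derivative at $t=0$. Then $\dot g=h+\delta^*X$, where $h\in H^1\cap L^\infty$ and $X,\n X\in L^\infty$.
\end{Prop}

\begin{proof}
We use induction on the dimension. For a circle of stationary length we may take $h=0$.

Let $x\in M$. After a subdivision depending smoothly on $t$, we may assume that $x$ is a vertex. Its links $N_t$ again satisfy the hypothesis, so $\dot g_N=h_N+\delta^*X_N$. Polar coordinates give a second identification of the simplices near $x$, in which $g_t=d\rho^2+\mathrm{sn}_\kappa^2(\rho)\,g_{N_t}$. It differs from the first by a family of maps whose velocity field is Lipschitz on each simplex and continuous across facets. Thus near $x$,
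$$\dot g=h_x+\delta^*X_x,\qquad h_x=\mathrm{sn}_\kappa^2(\rho)\,h_N,$$
with $h_x$, $X_x$ and $\n X_x$ bounded. Moreover $|\n h_x|\leq C\rho^{-1}(|h_N|+|\n h_N|)$, which is in $L^2$ in dimension at least $3$. In dimension $2$ we have $h_N=0$.

Radial cutoff functions have bounded Hessian. From them we build a finite partition of unity $(\chi_x)$ with bounded Hessians, and we set $X=\sum\chi_xX_x$. Then $\dot g-\delta^*X=\sum(\chi_xh_x-d\chi_x\cdot X_x)$ is in $H^1\cap L^\infty$.
\end{proof}

\section{Einstein metrics and the Bianchi gauge}\label{einstein}

Put $E(g)=\mathrm{ric}(g)+(n-1)g$. After scaling, our Einstein metrics satisfy $E(g)=0$. With the conventions of \cite{Be}, set
$$P=\n^*\n-2\mathring R,\qquad \beta=\delta+\tfrac12 d\tr,\qquad L=\n^*\n+(n-1)=\Delta+2(n-1).$$
The first two operators act on symmetric $2$-tensors and the third on $1$-forms. The following identities are classical (see \cite[1.K, 12.H]{Be} and \cite[\S\S3, 6, 7]{M1}):
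\begin{equation}\label{ids}
2E'=P-2\delta^*\beta,\qquad 2\beta\delta^*=L,\qquad E'\delta^*=0,\qquad \beta E'=0 .
\end{equation}
They imply $P\delta^*=\delta^*L$ and $\beta P=L\beta$. We also have $\tr Pk=(\Delta+2(n-1))\tr k$.

View $2$-tensors as $1$-forms with values in $T^*M$. Then $\n X=d^\n X=\delta^*X+\frac12dX$, the operator $(d^\n)^2$ is of order zero and given by the curvature, and on symmetric tensors
\begin{equation}\label{weitz}
P=\delta^\n d^\n+d^\n\delta^\n+Q,\qquad Q=(n-1)-\mathring R,\qquad \delta^\n=\delta .
\end{equation}
If $k$ has eigenvalues $k_i$, and $K_{ij}$ are the sectional curvatures of an eigenbasis, then
$$g(Qk,k)=-\sum_{i<j}K_{ij}(k_i+k_j)^2 .$$
So $Q$ is positive definite wherever the curvature is negative, since $n\geq3$. This is Fujitani's observation, see \cite[12.H]{Be}.

An \emph{infinitesimal Einstein deformation preserving the angles} is a symmetric tensor $h\in H^1$ with $E'h=0$. It is \emph{trivial} if $h=\delta^*X$ for some $X$.

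\section{The operator $d+\delta$ and the normalization equation}\label{dirac}

Let $D=d+\delta=\sum c(e_i)\n_{e_i}$, acting on forms of all degrees, where $c(v)=v\wedge\,-\,\iota_v$.

\begin{Thm}\label{gaffney}
Let $M$ be a cone-manifold with angles at most $2\pi$. If $\omega$ and $D\omega$ are $L^2$ near a point of $M$, then $\n\omega$ is $L^2$ near that point. If the curvature is bounded and $\omega,D\omega\in L^2(M)$, then $\omega\in H^1$.
\end{Thm}

\subsection{Flat cones}

On a flat cone-manifold $D^2=\n^*\n$, so Lemma \ref{dense} gives
\begin{equation}\label{flat}
\|D\omega\|=\|\n\omega\|\qquad(\omega\in H^1).
\end{equation}
The closure of $D|_{C_0^\infty}$ therefore has domain $H^1$. Thus the last assertion of the theorem is equivalent, in the flat case, to the essential self-adjointness of $D$.

Consider a cone $C(N)$ of dimension $m$. Trivialize the forms along rays by parallel transport, put $\nu=c(\p_\rho)$, and write $D=\nu(\p_\rho+T/\rho)$. The regular part is locally isometric to $\R^m$ by maps preserving $\rho$, and in such a chart $T=-\sum_{i<j}c(e_i)c(e_j)(x_i\p_j-x_j\p_i)$. So $T$ is a formally symmetric operator on $N$. If $\n^N$ is the restriction of the flat connection to $N=\{\rho=1\}$, then
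\begin{equation}\label{T}
T\nu+\nu T=(m-1)\nu,\qquad T^2-(m-2)T=(\n^N)^*\n^N,\qquad |T\psi|^2\leq(m-1)|\n^N\psi|^2 .
\end{equation}
The first identity comes from $\n^N_v\nu=c(v)$, and the second from expanding $D^2=\n^*\n$. The inequality is Cauchy--Schwarz.

\begin{Lem}\label{weighted}
Let $m\geq3$, and let $\psi\in H^1$ have bounded support away from the tip. Then
$$\|\rho^{1/2}D\psi\|\geq\tfrac{m-1}2\,\|\rho^{-1/2}\psi\| .$$
\end{Lem}

\begin{proof}
We may assume $\psi\in C_0^\infty$. For a test section $\phi$ on $N$, (\ref{T}) gives
$$\|T\phi\|^2-(m-2)\<T\phi,\phi\>\geq\tfrac1{m-1}\|T\phi\|^2 .$$
As $m\geq 3$, this says $\|T\phi\|^2\geq(m-1)\<T\phi,\phi\>$. Equivalently, $A=T-\frac{m-1}2$ satisfies $\|A\phi\|\geq\frac{m-1}2\|\phi\|$.

Now put $s=\log\rho$ and $\phi=\rho^{(m-1)/2}\psi$. With norms on $\R\times N$ on the right,
$$\|\rho^{1/2}D\psi\|^2=\|(\p_s+A)\phi\|^2=\|\p_s\phi\|^2+\|A\phi\|^2,\qquad \|\rho^{-1/2}\psi\|^2=\|\phi\|^2. \qedhere$$
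\end{proof}

\begin{Prop}\label{flatcone}
On a flat cone with angles at most $2\pi$, $\omega,D\omega\in L^2$ implies $\omega\in H^1$.
\end{Prop}

\begin{proof}
\emph{Dimension $2$.} Let the angle be $2\pi/\gamma$, with $\gamma\geq1$. We show that $D\omega=\pm i\omega$ has no nonzero $L^2$ solution. The even forms have a parallel frame, in which $T=-c(e_1)c(e_2)\p_\theta$. So over the circle $N$ they have a Hilbert basis of eigenvectors $\phi$ of $T$, with eigenvalues $\lambda\in\gamma\mathbb Z$. The $\nu\phi$ form a basis of the odd forms, and $T\nu\phi=(1-\lambda)\nu\phi$. A component $a\phi+b\,\nu\phi$ of $\omega$ satisfies
$$a'+\lambda a/\rho=\pm ib,\qquad b'+(1-\lambda)b/\rho=\mp ia .$$
The solutions that are $L^2$ at infinity are the multiples of $(K_\lambda,\pm iK_{1-\lambda})$, where $K$ is the modified Bessel function. This pair is in $L^2(\rho\,d\rho)$ only if $0<\lambda<1$, which is impossible.

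\emph{Products.} Suppose the result holds on $C'$, and let $\omega,D\omega\in L^2(\R\times C')$. Let $\omega_\epsilon$ be obtained by mollifying in the variable $t\in\R$. Then $\p_t\omega_\epsilon\in L^2$. The operator $D-c(dt)\p_t$ is $D_{C'}\oplus(-D_{C'})$, so we may apply the result and (\ref{flat}) on almost every slice. This gives $\omega_\epsilon\in H^1$. Then $\|\n\omega_\epsilon\|=\|D\omega_\epsilon\|\leq\|D\omega\|$, and hence $\omega\in H^1$.

\emph{The tip.} Let $m\geq3$, and assume the result in dimension $m-1$. By (\ref{flat}) it suffices to treat $\omega$ with bounded support. Multiplying by Lipschitz cutoffs and using the product case, we see that $\omega$ is locally $H^1$ away from the tip.

Put $f=\min(\rho^{1/2}/\epsilon,\rho^{-1/2})$, so that $|f'|=f/2\rho$ and $\rho^{1/2}f\leq1$. Lemma \ref{weighted} applies to $f\omega$: indeed $\rho^{-1/2}f\omega\in L^2$, so the error made by cutting off at $\rho=\eta$ tends to $0$ with $\eta$. We obtain
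$$\tfrac{m-1}2\|\rho^{-1/2}f\omega\|\leq\|D\omega\|+\tfrac12\|\rho^{-1/2}f\omega\| .$$
Since $\rho^{-1/2}f=\min(1/\epsilon,1/\rho)$ and $m\geq3$, letting $\epsilon\to0$ gives $\omega/\rho\in L^2$. If $\omega_\eta\in H^1$ is $\omega$ cut off at $\rho=\eta$, then $\|\n\omega_\eta\|=\|D\omega_\eta\|\leq\|D\omega\|+C\|\omega/\rho\|$. So $\omega\in H^1$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{gaffney}]
Work in a chart of Definition \ref{defcone}. On the whole of $C(N)$ define $g_1=g_0+\chi(\rho/\eta)(g-g_0)$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $|g_1-g_0|\leq C\eta$ and $\n^{g_0}g_1$ is bounded.

The square root of $g_0^{-1}g_1$ and the ratio of the volume forms identify the two $L^2$ spaces unitarily, and preserve $H^1$. Under this identification $D_{g_1}=D_{g_0}+B$, where $B$ is symmetric and, by (\ref{flat}),
$$\|B\omega\|\leq C\eta\|D_{g_0}\omega\|+C'\|\omega\| .$$
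For small $\eta$, Proposition \ref{flatcone} and the Kato--Rellich theorem show that the closure of $D_{g_1}$ is self-adjoint with domain $H^1$. So $H^1$ is also its maximal domain. Applying this to a cutoff of $\omega$ proves the local statement.

If the curvature is bounded, the Weitzenb\"ock formula and Lemma \ref{dense} give $\|\n\omega\|^2\leq\|D\omega\|^2+C\|\omega\|^2$ on $H^1$. Cutting off at infinity then proves the global statement.
\end{proof}

\begin{Cor}\label{normal}
Suppose in addition that $E(g)=0$ and that the curvature is bounded. For each $1$-form $\phi\in L^2$ there is a unique $X\in H^1$ with $LX=\phi$. Moreover $dX$ and $\delta X$ are in $H^1$.
\end{Cor}

\begin{proof}
Existence and uniqueness follow from the Lax--Milgram theorem and Lemma \ref{dense}. The form $DX$ is in $L^2$, and so is $D(DX)=\phi-2(n-1)X$. Hence $DX=dX+\delta X\in H^1$.
\end{proof}

\section{Infinitesimal rigidity of cone-manifolds}\label{rigidity}

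\begin{Thm}\label{rigid}
Let $M$ be an Einstein cone-manifold of dimension $n\geq3$, with bounded negative sectional curvature and cone angles at most $2\pi$. If $h\in H^1$ satisfies $E'h=0$, then $h=\delta^*X$ for a unique $X\in H^1$.
\end{Thm}

\begin{proof}
By Corollary \ref{normal} there is a unique $X\in H^1$ with $LX=2\beta h$. By (\ref{ids}), no other $X$ can satisfy $h=\delta^*X$. From here we follow \cite[\S7]{M1}.

The tensor $k=h-\delta^*X$ satisfies $\beta k=0$ and $Pk=0$. Its trace $\tr h+\delta X$ is in $H^1$ and is annihilated by $\Delta+2(n-1)$, so it vanishes by Lemma \ref{dense}. Hence $\delta k=0$, and (\ref{weitz}) becomes
\begin{equation}\label{codazzi}
\delta^\n d^\n k+Qk=0 .
\end{equation}

Write $k=u-d^\n X$, where $u=h+\frac12dX\in H^1$. Choose $u_j,X_j\in C_0^\infty$ converging to $u,X$ in $H^1$, and set $k_j=u_j-d^\n X_j$. Then $k_j\to k$ in $L^2$. Since the curvature is bounded, $d^\n k_j=d^\n u_j-(d^\n)^2X_j$ also converges in $L^2$, to $d^\n k$. Testing (\ref{codazzi}) against $k_j$ and passing to the limit gives
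$$\|d^\n k\|^2+\<Qk,k\>=0 .$$
As $Q$ is positive definite, $k=0$.
\end{proof}

\begin{Cor}\label{polyrigid}
In Proposition \ref{poly}, suppose that $M$ is hyperbolic, of dimension at least $3$, with angles at most $2\pi$. Then $\dot g=\delta^*X$ for a unique $X\in H^1$.
\end{Cor}

\begin{proof}
Off the codimension $2$ skeleton, differentiating the developing maps shows that $\dot g$ is locally of the form $\delta^*V$. So the tensor $h\in H^1$ of Proposition \ref{poly} satisfies $E'h=0$ there. The proof of Lemma \ref{dense} applies to the skeleton, so the equation holds on all of $M\setminus\Sigma$. Now apply Theorem \ref{rigid}.
\end{proof}

\begin{Cor}\label{stoker}
Let $\mathcal P$ be a compact convex polytope of dimension $n\geq3$ in $\mathbb H^n$. Every sufficiently close polytope with the same face lattice and the same dihedral angles is congruent to $\mathcal P$.
\end{Cor}

\begin{proof}
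Take a pulling triangulation of $\mathcal P$; it has no new vertices and depends only on the face lattice. For each simplex $\sigma$ of codimension $2$, the sum $\theta_\sigma$ of the dihedral angles at $\sigma$ is a smooth function of the tuple $v$ of vertices.

Suppose that non-congruent polytopes as in the statement converge to $\mathcal P$. Move each of them by an isometry so that its tuple of vertices is as close to $v$ as possible. In the limit we get a unit tangent vector $\dot v$, orthogonal to the orbit of $v$, with $d\theta_\sigma(\dot v)=0$ for all $\sigma$.

Move the vertices with velocity $\dot v$. The simplices then move with a Lipschitz velocity field $V$ on $\mathcal P$, and $\dot g=2\delta^*V$. Corollary \ref{polyrigid} applies to the double of $\mathcal P$ and gives $\dot g=\delta^*X$. By uniqueness $X$ is invariant under the reflection of the double, so it is tangent to the facets. On $\mathcal P$, the field $V-X/2$ is Killing. Hence $X$ is continuous on $\mathcal P$, and being tangent to all facets it vanishes at the vertices. So $\dot v$ is tangent to the orbit, a contradiction.
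\end{proof}

\section{Study of the linearized Einstein equation}\label{linear}

From now on $M$ is compact and hyperbolic, $\Sigma$ is a co-oriented submanifold of codimension $2$, and all angles are less than $2\pi$.

\subsection{Local model and function spaces}

Near a component of angle $\alpha$, put $\gamma=2\pi/\alpha>1$, $r=2\tanh(\frac12\mathrm{dist}(\cdot,\Sigma))$ and $w=re^{i\theta}$, with $\theta\in\R/\alpha\mathbb Z$. On a tube $\{r<a\}$,
$$g=\Omega_1^2|dw|^2+\Omega_2^2g_\Sigma,\qquad \Omega_1=(1-r^2/4)^{-1},\quad\Omega_2=(1+r^2/4)\Omega_1 .$$
The coordinate $\theta$ is only locally defined, up to a constant. However $d\theta$, $\p_\theta$ and the horizontal lifts of vector fields on $\Sigma$ are global. We fix a cutoff $\chi(r)$, equal to $1$ near $0$ and supported in $[0,a/2)$. Statements about the tube are understood after multiplication by $\chi$.

Let $\n^0$ be the connection of the product metric $|dw|^2+g_\Sigma$, and $\Delta^0=(\n^0)^*\n^0=\Delta_w+\Delta_y$. The indices $w$ and $y$ refer to the normal and horizontal directions. The tensor $\Gamma=\n-\n^0$ is $O(r)$ and has bounded derivatives, so the two metrics have the same Sobolev spaces. Writing $*$ for contractions with bounded coefficients,
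\begin{equation}\label{model}
\begin{aligned}
Pk&=\Omega_1^{-2}\Delta_wk+\Omega_2^{-2}\Delta_yk+\Gamma*\n^0k+O(1)*k,\\
\delta k&=\Omega_1^{-2}\delta_wk+\Omega_2^{-2}\delta_yk+\Gamma*k .
\end{aligned}
\end{equation}

Split a symmetric tensor as $k=k_0+k_1+k_2$. Here $k_2$ is the trace-free normal part, $k_1$ is the mixed part, and $k_0$ consists of the normal trace and the horizontal part. This splitting is $\n^0$-parallel. With $\varepsilon=dr+ir\,d\theta$ and $\varepsilon^{-1}=\bar\varepsilon$, write
$$k_s=\mathrm{Re}(u_s\varepsilon^s),\qquad \bar\p k_s=v_s\varepsilon^{s-1},\qquad v_s=\Big(\p_r+\frac{s+i\p_\theta}r\Big)u_s .$$
Thus $u_0=k_0$, $u_1$ is a complex horizontal $1$-form and $u_2$ is a complex function. Up to parallel identifications:
\begin{itemize}
\item $\bar\p k_0$ is the normal gradient of $k_0$;
\item $\bar\p k_1$ consists of the normal divergence and curl of $k_1$;
\item $\bar\p k_2$ is the normal divergence of $k_2$, and equally its normal curl.
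\end{itemize}
In each case $\Delta_wk_s$ is a contraction of $\n^0\bar\p k_s$.

Let $\cV$ be the Hilbert space of symmetric tensors with $k,d^\n k,\delta k\in L^2$.

\begin{Lem}\label{V}
A tensor $k$ is in $\cV$ if and only if it is $H^1$ away from $\Sigma$ and, on the tube,
$$k_0,\,k_1\in H^1,\qquad k_2,\ \n_yk_2,\ \bar\p k_2\in L^2 .$$
In that case $r\n k\in L^2$.
\end{Lem}

\begin{proof}
Let $k\in\cV$ and let $Y$ be a horizontal lift. The $1$-form $k(\cdot,Y)$ has its differential and codifferential in $L^2$, so it is $H^1$ by Theorem \ref{gaffney}. Contracting $d^\n k$ gives $d\tr k+\delta k\in L^2$. Hence $k_0,k_1\in H^1$. Next,
$$(\n_Yk)(x,z)=d^\n k(Y,x;z)+(\n_xk)(Y,z)$$
shows that $\n_yk\in L^2$, and then $\delta k\in L^2$ gives $\bar\p k_2\in L^2$. The converse holds because $d^\n k_2$ and $\delta k_2$ only involve $k_2$, $\n_yk_2$ and $\bar\p k_2$. Interior regularity and the bound on $r\n k$ follow from (\ref{weitz}), applied on balls of radius comparable to $r$.
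\end{proof}

We define two more Hilbert spaces, with their evident norms.
\begin{itemize}
\item $\cD$ consists of the $k\in\cV$ that are $H^2$ away from $\Sigma$ and satisfy, on the tube, $\bar\p k_s\in H^1$ for $s=0,1,2$ and $\Lie_Yk\in\cV$ for all horizontal lifts $Y$.
\item $\cX$ consists of the $h\in H^2$ with $r^{-2}h^\perp\in L^2$ on the tube. Here $h^\perp$ is $h$ minus its average under the rotations. By interpolation, $r^{-1}\n h^\perp\in L^2$ as well.
\end{itemize}
If $k\in\cD$, then $\n_y^2k\in L^2$, and $\n_yk_0$, $\n_yk_1$ and $\Gamma*k$ are in $H^1$. So (\ref{model}) shows that $P:\cD\to L^2$ and $\beta:\cD\to H^1$ are bounded.

Call a smooth vector field on $M\setminus\Sigma$ \emph{admissible} if near $\Sigma$ it equals $c_1r\p_r+c_2\p_\theta+Y$, with $c_1,c_2$ constant and $Y$ a horizontal lift. Fix finitely many admissible fields $Z_i$ that span the tangent space at every point. We include $\chi r\p_r$, $\chi\p_\theta$, and fields $\chi Y$ where the $Y$ span $T\Sigma$. For any of our spaces $B$, let
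$$B_m=\{u:\ \Lie_{Z_{i_1}}\cdots\Lie_{Z_{i_j}}u\in B\ \text{ for all } j\leq m\}.$$
These are conormal spaces, as in \cite{Ma}.

Let $\phi_\tau$ be the flow of an admissible field, or a composition of such flows. Near $\Sigma$, the metric $\phi_\tau^*g$ has the same form as $g$, with $\Omega_1$, $\Omega_2$ and $g_\Sigma$ depending smoothly on $\tau$. By Lemma \ref{V} and (\ref{model}), $\phi_\tau^*$ acts boundedly on $\cV$ and $\cD$, and the operators
\begin{equation}\label{smooth}
d^\n,\delta:\cV\to L^2,\qquad P:\cD\to L^2,\qquad\beta:\cD\to H^1
\end{equation}
of the metric $\phi^*_\tau g$ depend smoothly on $\tau$. Differentiating in $\tau$ shows that their iterated commutators with the $\Lie_{Z_i}$ are bounded between the same spaces. In particular $P:\cD_m\to L^2_m$ and $\beta:\cD_m\to H^1_m$ are bounded.

\subsection{Removing the singular terms}

\begin{Prop}\label{remove}
There is a bounded linear map $S$ from $\cD$ to the $H^1$ $1$-forms such that $\Pi=1-\delta^*S$ is bounded from $\cD_m$ to $\cX_m$ for every $m\geq0$.
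\end{Prop}

\begin{proof}
We may assume that $k\in\cD$ is supported in the tube. Interior elliptic estimates on balls of radius comparable to $r$ give, for any $h$ supported in the tube,
\begin{equation}\label{whitney}
\|h\|_\cX\leq C(\|r^{-2}h\|+\|\Delta^0h\|).
\end{equation}

Expand $u_s=\sum_pu_{s,p}e^{ip\gamma\theta}$. Each $u_{s,p}$ is a section, depending on $r$, of a tensor bundle of $\Sigma$ twisted by a flat unitary line bundle. The operator $\Delta^0$ preserves this decomposition, and $\Delta^0k\in L^2$. Put $\mu=p\gamma-s$. Then $v_{s,p}=(\p_r-\mu/r)u_{s,p}$, and $\n^0_{\p_\theta}$ acts on this mode of $\bar\p k_s$ by $i(\mu+1)$. So
\begin{equation}\label{angular}
\sum_{s,p}|\mu+1|^2\,\|v_{s,p}/r\|^2\leq C\|k\|_\cD^2 .
\end{equation}
Because $\gamma>1$, every pair $(s,p)$ falls in one of the following three classes.

\medskip
\emph{(a) The modes with $|\mu|>1$.} Hardy's inequality gives $|\mu-1|\,\|u_{s,p}/r^2\|\leq\|v_{s,p}/r\|$. For $\mu>1$ we integrate from $r=a$. For $\mu<-1$ we integrate from $r=0$, and the homogeneous solution $r^\mu$ is excluded because it is not $L^2$. By (\ref{angular}) and (\ref{whitney}), the sum of these modes is in $\cX$.

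\medskip
\emph{(b) The modes $(0,0)$ and $(1,0)$.} Their sum is rotation invariant, lies in $H^1$, and has its $\Delta^0$ in $L^2$. Its components in the polar frame define a tensor with the same properties on the smooth product of a disc with $\Sigma$. By Lemma \ref{dense} the equation holds across $\Sigma$, so this tensor is $H^2$. Hence the sum is in $\cX$.

\medskip
\emph{(c) The modes with $p\geq1$ and $\mu\leq1$.} There are at most three. They have $s\in\{1,2\}$ and $\mu>-1$, and $\mu>0$ if $s=1$.

Let $F=w^{p\gamma}$. The harmonic tensor $(\n^0)^sF$ is a nonzero multiple of $r^\mu e^{ip\gamma\theta}\varepsilon^s$. So the mode is $\mathrm{Re}\,(b\cdot(\n^0)^sF)$, where $b=b(r,y)$ is a twisted function if $s=2$ and a twisted horizontal $1$-form if $s=1$. Put $\Lambda=(1+\Delta_y)^{1/2}$. By (\ref{angular}) and the definition of $\cD$,
$$[b]:=\|r^{\mu-1}\p_rb\|+\|r^\mu\p_r^2b\|+\|r^\mu\Lambda^2b\|\leq C\|k\|_\cD .$$

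We smooth $b$ at scale $r$. Take $\varphi\in C_0^\infty(\frac12,1)$, nonnegative with integral $1$, and set
$$Jb(r)=\int\varphi(\sigma)b(\sigma r)\,d\sigma,\qquad\tilde b=\chi(r\Lambda)Jb .$$
We claim that
\begin{align}
\|r^{\mu-2}(b-\tilde b)\|&\leq C[b],\label{e1}\\
\|r^{\mu-2}(r\Lambda)^l(r\p_r)^i\tilde b\|&\leq C_{il}[b]\qquad\text{if $i\geq1$, or $l\geq2$, or $l=1$ and $\mu>0$.}\label{e2}
\end{align}
Expanding in eigensections, we may treat $\Lambda$ as a number $\geq1$. The operator $J$ commutes with $r\p_r$, and each $(r\p_r)^iJ$ is bounded on $L^2$ with any power of $r$ as weight. Then (\ref{e1}) follows from
$$|1-\chi(r\Lambda)|\leq C(r\Lambda)^2,\qquad |b-Jb|(r)\leq\int_{r/2}^r|\p_rb| .$$
In (\ref{e2}), the terms in which a derivative falls on $Jb$ are bounded by $\|r^{\mu-1}\p_rb\|$. If $i\geq1$ or $l\geq2$, the remaining term carries a factor $O((r\Lambda)^2)$, so it is bounded by $\|r^\mu\Lambda^2b\|$. The last case reduces to $i=l=1$ by Hardy's inequality $\mu\|r^{\mu-1}\Lambda\tilde b\|\leq\|r^\mu\Lambda\p_r\tilde b\|$.

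Now define a complex $1$-form $X$, and compute its symmetrized derivative $\delta_0^*X$ for the product metric:
$$\begin{array}{lll}
s=1:&X=F\tilde b,&\delta_0^*X=\tilde b\cdot\n^0F+F\,\delta_0^*\tilde b,\\[1mm]
s=2:&X=\tilde b\,dF-F\,d\tilde b,\quad&\delta_0^*X=\tilde b\,(\n^0)^2F-F\,(\n^0)^2\tilde b .
\end{array}$$
In both cases $\|X\|_{H^1}\leq C[b]$, and
$$b\cdot(\n^0)^sF-\delta^*X=(b-\tilde b)\cdot(\n^0)^sF\ \mp\ F*(\n^0)^s\tilde b\ +\ \Gamma*X .$$
We bound the three terms in $\cX$ by $C[b]$.

For the first we use (\ref{whitney}) and (\ref{e1}). Its Laplacian only involves $r^\mu\p_r^2$, $r^{\mu-1}\p_r$ and $r^\mu\Delta_y$ applied to $b-\tilde b$, and these are controlled by $[b]$ and (\ref{e2}).

For the second, note that $|F|=r^{\mu+s}$. This term and its derivatives $r^j\n^j$ are therefore controlled by the quantities $r^\mu(r\Lambda)^l(r\p_r)^i\tilde b$ with $i\geq1$ or $l\geq s$. All of these are covered by (\ref{e2}).

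The third involves the same quantities for arbitrary $i$ and $l$, but multiplied by $r^2$. It is bounded by $\|r^\mu b\|\leq[b]$.

\medskip
Let $Sk$ be the sum of the forms $\mathrm{Re}\,X$ over the modes in (c). This proves the case $m=0$.

For general $m$, the admissible fields preserve the modes near $\Sigma$, so (a) and (b) apply to the derivatives of $k$. In (c), horizontal derivatives are controlled by powers of $\Lambda$, and $[(r\p_r)^i\Lambda^lb]\leq C\|k\|_{\cD_m}$ for $i+l\leq m$. The map $b\mapsto\tilde b$ commutes with $\Lambda$. Its commutator with $r\p_r$ is obtained by replacing $\chi(x)$ with $x\chi'(x)$. This function vanishes near $0$, so the resulting terms satisfy (\ref{e2}) for all $i$ and $l$. The same estimates therefore give the bound in $\cX_m$.
\end{proof}

\subsection{Solving the equation}

We invert $P$ on a domain that allows the singular terms just described. The choice of a suitable self-adjoint extension of $P$ is also central in \cite{MM}.

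\begin{Prop}\label{iso}
For every $m\geq 0$, the map $P:\cD_m\to L^2_m$ is an isomorphism.
\end{Prop}

\begin{proof}
\emph{Injectivity.} Let $k\in\cD$ satisfy $Pk=0$. Then $\beta k\in H^1$ and $L\beta k=0$, so $\beta k=0$. Hence $E'\Pi k=E'k=0$. Theorem \ref{rigid}, applied to $\Pi k$, shows that $k=\delta^*X$ with $X\in H^1$. Finally $LX=2\beta k=0$, so $k=0$.

\emph{Surjectivity for $m=0$.} The form
$$q(k,l)=\<d^\n k,d^\n l\>+\<\delta^\n k,\delta^\n l\>+\<Qk,l\>$$
is coercive on $\cV$. So for $f\in L^2$ there is $k\in\cV$ with $q(k,l)=\<f,l\>$ for all $l\in\cV$. By (\ref{weitz}), $Pk=f$, and $k$ is $H^2$ away from $\Sigma$. We show in three steps that $k\in\cD$.

(i) Let $Z$ be admissible, with flow $\phi_\tau$. By Lemma \ref{V}, $\Lie_Z:\cV\to L^2$ is bounded, so $\|\phi_\tau^*l-l\|\leq C|\tau|\,\|l\|_\cV$. If $q_\tau$ is the form of $\phi_\tau^*g$, then
$$q(\phi_\tau^*k-k,l)=(q-q_\tau)(\phi_\tau^*k,l)+\<f,\phi_{-\tau}^*l-l\>=O(\tau)\|l\|_\cV,$$
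by (\ref{smooth}). The difference quotients are bounded in $\cV$, so $\Lie_Zk\in\cV$.

(ii) By (i) and (\ref{model}), $\Delta^0k_s\in L^2$ for each $s$. Contracting $k_0$ and $k_1$ with horizontal lifts, and taking the normal trace, gives functions and $1$-forms $\eta\in H^1$ with $\Delta^0\eta\in L^2$. Theorem \ref{gaffney} for the product metric, applied to $D\eta$, shows that $\bar\p k_0$ and $\bar\p k_1$ are in $H^1$.

(iii) By (\ref{model}), $\bar\p k_2\in H^1$ will follow once we know that $\delta k\in H^1$. Let $X\in H^1$ with $LX\in L^2$. Corollary \ref{normal} gives $dX\in H^1$, so $\delta^*X=\n X-\frac12dX$ is in $\cV$.

The formula for $q(k,l)$ makes sense for non-symmetric $l$. It vanishes when $l$ is a $2$-form in $C_0^\infty$, because $Pk$ is symmetric. By density it vanishes for $l=dX$. Therefore
$$q(k,\delta^*X)-\<\delta k,LX\>=\<d^\n k,(d^\n)^2X\>-(n-1)\<\delta k,X\>+\<Qk,\n X\> .$$
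The right side is continuous in $X\in H^1$. It vanishes for $X\in C_0^\infty$, since $P\delta^*=\delta^*L$. So it always vanishes, and $\<\delta k,LX\>=\<f,\delta^*X\>$.

Let $W\in H^1$ be the weak solution of $LW=\delta f$. Then $\<W,LX\>=\<f,\delta^*X\>$ as well. As $LX$ is an arbitrary element of $L^2$, we get $\delta k=W\in H^1$. So $P:\cD\to L^2$ is bijective, and hence an isomorphism.

\emph{Higher $m$.} Suppose that $f$ and $\Lie_Zf$ are in $L^2$, and let $P_\tau$ be the operator of $\phi_\tau^*g$. Then
$$P(\phi_\tau^*k-k)=(P-P_\tau)\phi_\tau^*k+\phi_\tau^*f-f$$
is $O(\tau)$ in $L^2$, so $\Lie_Zk\in\cD$. Since the iterated commutators of $P$ with the $\Lie_{Z_i}$ are bounded from $\cD$ to $L^2$, the result follows by induction on $m$.
\end{proof}

\section{Changing the cone angles}\label{nonlinear}

\begin{Thm}\label{exist}
Let $(M,g)$ be a compact hyperbolic cone-manifold of dimension $n\geq3$. Suppose that its singular locus is a co-oriented submanifold of codimension $2$, with components $\Sigma_1,\dots,\Sigma_\ell$ and angles $\alpha_i<2\pi$. Fix $j\geq3$.

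For all small $t\in\R^\ell$ there is a $C^j$ metric $\hat g_t$ on $M\setminus\Sigma$, depending real-analytically on $t$, with $\hat g_0=g$ and
$$\mathrm{ric}(\hat g_t)=-(n-1)\hat g_t .$$
Its curvature is in $L^2$, and near $\Sigma_i$,
$$\hat g_t=f_i\,\big(dr^2+(1+t_i)^2r^2d\theta^2\big)+\hat g_{\Sigma_i}+O(r|\log r|),$$
where $f_i$ is a positive function and $\hat g_{\Sigma_i}$ is a metric on $\Sigma_i$. In particular, the cone angle along $\Sigma_i$ is $(1+t_i)\alpha_i$.
\end{Thm}

Because of the logarithm, these metrics are conical in a slightly weaker sense than that of Definition \ref{defcone}.

\begin{proof}
Fix $m\geq2n+j$.

\emph{Background metrics.} Let $g_t$ be obtained from $g$ by replacing $d\theta$ with $(1+t_i\chi)d\theta$ in the $i$-th tube. It is hyperbolic near $\Sigma$ and has the required angles. The same substitution defines an isometry $I_t$ from the covariant tensor bundles of $g$ to those of $g_t$. Put $\n^t=I_t^{-1}\n^{g_t}I_t$. Near $\Sigma_i$,
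\begin{equation}\label{conn}
\n^t=\n-\frac{t_i}{1+t_i}\,d\theta\otimes\Lie_{\p_\theta},
\end{equation}
and elsewhere $\n^t$ has smooth coefficients, analytic in $t$.

The last term of (\ref{conn}) vanishes on rotation invariant tensors. So $\n^th-\n h$ and $\n^t\n^th-\n\n h$ only involve $h^\perp$ near $\Sigma$, and $r^{-2}h^\perp$, $r^{-1}\n h^\perp$, $\n^2h^\perp$ are in $L^2$ for $h\in\cX$. Hence
$$\n^t:\cX_m\to H^1_m,\qquad\n^t\n^t:\cX_m\to L^2_m$$
are bounded and analytic in $t$.

\emph{Products.} The Sobolev inequalities on the two-dimensional cone, applied to pointwise norms, give $H^1\subset L^2_yL^4_w$ and $H^2\subset L^2_yL^\infty_w$ on the tube. With $n$ admissible derivatives to spare, $L^2_y$ can be replaced by $L^\infty_y$, both here and in $L^2=L^2_yL^2_w$. When $m\geq2n$ derivatives fall on a product, one factor has $n$ to spare. Together with the usual Sobolev inequalities away from $\Sigma$, this gives continuous inclusions
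$$H^2_m\subset L^\infty,\qquad H^2_m\cdot L^2_m\subset L^2_m,\qquad H^1_m\cdot H^1_m\subset L^2_m .$$

Now
$$I_t^{-1}E(g_t+I_th)=I_t^{-1}E(g_t)+(n-1)h+F_1(h)*\n^t\n^th+F_2(h)*\n^th*\n^th,$$
where $F_1,F_2$ are universal convergent power series and $E(g_t)\in C_0^\infty$. So this expression is an analytic map from a neighbourhood of $0$ in $\R^\ell\times\cX_m$ to $L^2_m$. The same argument shows that the full curvature of $g_t+I_th$ is in $L^2$.

\emph{The gauged equation.} Consider the analytic map
$$\Phi(t,k)=I_t^{-1}E(g_t+I_t\Pi k)+\delta^*\beta k,$$
from a neighbourhood of $0$ in $\R^\ell\times\cD_m$ to $L^2_m$. The metric is built from $\Pi k$, while the gauge term is built from $k$. We have $\Phi(0,0)=0$. Since $E'\delta^*=0$, the derivative in $k$ at the origin is
$$E'\Pi+\delta^*\beta=E'+\delta^*\beta=\tfrac12P .$$
By Proposition \ref{iso} and the implicit function theorem, there is an analytic solution $k(t)$ of $\Phi=0$ with $k(0)=0$. Put
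$$h=\Pi k(t),\qquad W=\beta k(t)\in H^1,\qquad\hat g_t=g_t+I_th .$$
This metric is $C^j$ on $M\setminus\Sigma$, and $f=I_t^{-1}E(\hat g_t)$ equals $-\delta^*W$.

\emph{The gauge term vanishes.} We use the Bianchi identity, as in \cite{Bi}. The equation $\beta_{\hat g_t}E(\hat g_t)=0$ reads
$$\beta f=(\n^t-\n)*f+F_3(h)*\n^tf+F_4(h)*\n^th*f,\qquad F_3(0)=0 .$$
Pair it with a $1$-form $X\in C_0^\infty$ and integrate by parts. This gives
$$|\<f,\beta^*X\>|\leq C\|f\|\Big((|t|+\|h\|_{L^\infty})\big(\|X\|_{H^1}+\|r^{-1}\Lie_{\p_\theta}X\|\big)+\big\||\n^th|\,|X|\big\|\Big),$$
where the term with $\Lie_{\p_\theta}$ is taken on the tubes.

On the $p$-th mode of a $1$-form, $\Lie_{\p_\theta}$ acts by $ip\gamma$, and $\n^0_{\p_\theta}$ acts by $i(p\gamma-\sigma)$ with $\sigma\in\{0,\pm1\}$. As $\gamma>1$, it follows that $\|r^{-1}\Lie_{\p_\theta}X\|\leq C\|X\|_{H^1}$. The last term is at most $C\|h\|_{\cX_m}\|X\|_{H^1}$, by the mixed norm estimates above. Since $2\beta\delta^*=L$ and $\|h\|_{\cX_m}\leq C|t|$, we obtain
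$$|\<\n W,\n X\>+(n-1)\<W,X\>|\leq C|t|\,\|W\|_{H^1}\|X\|_{H^1}.$$
By Lemma \ref{dense} we may take $X=W$. So $W=0$ for small $t$, and $\hat g_t$ is Einstein.

\emph{Behaviour along $\Sigma$.} Sobolev's inequality in the variables $(\log r,\theta,y)$ shows that elements of $L^2_{m}$ are $O(1/r)$. Hence $|h^\perp|=O(r)$ and $|\n^2h|=O(1/r)$. Integrating along rays gives $|\n h|=O(|\log r|)$, and then $h=h_*+O(r|\log r|)$, where $h_*$ is the radial limit of $h$. This limit is rotation invariant because $h^\perp\to0$, and it is annihilated by $\n^0_{\p_\theta}$ because $r\n h\to0$. So it is the sum of a multiple of $|dw|^2$ and a horizontal tensor, both depending only on $y$. This is the stated form.
\end{proof}

\begin{Cor}
Under the same hypotheses, let $\dot t\in\R^\ell$. Consider the solutions of $E'h=0$ that change the angles by $\dot t$, meaning that $h-\sum\dot t_i\,\p_{t_i}g_t|_{t=0}\in H^1$. Such a solution exists, it is unique up to trivial deformations, and it can be chosen tangent to a path of Einstein cone metrics.
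\end{Cor}

\begin{proof}
The tensor $\sum\dot t_i\,\p_{t_i}\hat g_t|_{t=0}$ is a solution. Two solutions differ by an $H^1$ solution, which is trivial by Theorem \ref{rigid}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Be} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Bi} O.~Biquard, \emph{Métriques d'Einstein asymptotiquement symétriques}, Astérisque 265 (2000).
\bibitem{Ch} J.~Cheeger, A vanishing theorem for piecewise constant curvature spaces, Lecture Notes in Math. 1201, Springer, 1986.
\bibitem{Chou} A.~Chou, The Dirac operator on spaces with conical singularities and positive scalar curvatures, Trans. Amer. Math. Soc. 289 (1985).
\bibitem{FP} J.~Fine and B.~Premoselli, Examples of compact Einstein four-manifolds with negative curvature, J. Amer. Math. Soc. 33 (2020).
\bibitem{Fr} T.~Friedrich, Der erste Eigenwert des Dirac-Operators einer kompakten Riemannschen Mannigfaltigkeit nichtnegativer Skalarkrümmung, Math. Nachr. 97 (1980).
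\bibitem{HJ} U.~Hamenstädt and F.~Jäckel, Negatively curved Einstein metrics on Gromov--Thurston manifolds, preprint, 2024.
\bibitem{HLV} L.~Hartmann, M.~Lesch and B.~Vertman, On the domain of Dirac and Laplace type operators on stratified spaces, arXiv:1709.01636.
\bibitem{HK} C.~Hodgson and S.~Kerckhoff, Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery, J. Differential Geom. 48 (1998), 1--59.
\bibitem{Iz} I.~Izmestiev, Examples of infinitesimally flexible 3-dimensional hyperbolic cone-manifolds, arXiv:0910.2876.
\bibitem{Ko} N.~Koiso, Non-deformability of Einstein metrics, Osaka J. Math. 15 (1978).
\bibitem{LS} M.~Li and S.~Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.
\bibitem{Ma} R.~Mazzeo, Elliptic theory of differential edge operators I, Comm. Partial Differential Equations 16 (1991).
\bibitem{MM} R.~Mazzeo and G.~Montcouquiol, Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra, J. Differential Geom. 87 (2011), 525--576.
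\bibitem{M1} G.~Montcouquiol, Rigidité infinitésimale de cônes-variétés Einstein à courbure négative, arXiv:math/0503195.
\bibitem{M2} G.~Montcouquiol, Déformations Einstein infinitésimales de cône-variétés hyperboliques, arXiv:math/0603514.
\bibitem{M3} G.~Montcouquiol, Deformations of hyperbolic convex polyhedra and 3-cone-manifolds, arXiv:0903.4743.
\bibitem{Oz} T.~Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.
\bibitem{Th} W.~Thurston, Shapes of polyhedra and triangulations of the sphere, Geom. Topol. Monogr. 1 (1998).
\bibitem{WX} J.~Wang and Z.~Xie, On Gromov's flat corner domination conjecture and Stoker's conjecture, arXiv:2203.09511.
\bibitem{WXY} J.~Wang, Z.~Xie and G.~Yu, On Gromov's dihedral extremality and rigidity conjectures, arXiv:2112.01510.
\bibitem{We} H.~Weiss, The deformation theory of hyperbolic cone-3-manifolds with cone-angles less than $2\pi$, Geom. Topol. 17 (2013), 329--367.
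\bibitem{Wi} M.~Winter, A short polyhedral proof of the infinitesimal Stoker conjecture, arXiv:2609.14645.
\end{thebibliography}

\end{document}
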